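\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcounter{num}[subsection]
\renewcommand{\thenum}{(\thesubsection.\arabic{num})}
\newcommand{\para}{\medskip\refstepcounter{num}\noindent\thenum\ }
\newenvironment{stat}[1]{\medskip\refstepcounter{num}\noindent
{\sc \thenum\ #1.}\ \it}{\par\medskip}
\newenvironment{note}[1]{\medskip\refstepcounter{num}\noindent
{\sc \thenum\ #1.}\ }{\par\medskip}
\newenvironment{pf}{\noindent{\sc Proof.}\ }{\hfill Q.E.D.\par\medsk}
\newcommand{\medsk}{\medskip}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\tF}{\mathrm F}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\Inj}{Inj}
\DeclareMathOperator*{\hocolim}{hocolim}

\title{A Kan--Thurston theorem for groups of type $\tF_\infty$}
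\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $2\le n\le\infty$. We prove that a connected complex with finitely
presented fundamental group is a plus construction of a group of type
$\tF_n$ if and only if, up to homotopy, it has a finite $n$-skeleton and
can be recursively enumerated. As a consequence we determine the
sequences of integral homology groups of groups of type $\tF_n$. For
$n=2$ this settles the realization problem left open by Baumslag, Dyer
and Miller. The groups are built from infinite dimensional complexes of
groups, whose asphericity is deduced from the finite dimensional case by
means of the recursion theorem.
\medskip

{\footnotesize\noindent{\sc Keywords:} acyclic map, finiteness
properties, homology of groups, complex of groups, recursive
presentation.}
\end{abstract}

\section*{Introduction}

In 1976 Kan and Thurston \cite{KT} proved that every connected complex
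$X$ receives an acyclic map $BG\to X$ from the classifying space of a
discrete group. If $X$ is finite, $BG$ can be taken finite
\cite{BDH,Mau}, and even nonpositively curved \cite{Lea}. These
constructions use new generators for every simplex. They do not give a
finitely generated group when $X$ is infinite dimensional, even if it has
only finitely many cells in each dimension, like $\mathbb{CP}^\infty$.
Particular infinite dimensional spaces are known to come from groups of
type $\tF_\infty$, through computations with Thompson groups
\cite{GS,SW}.
\medskip

The closest general result is due to Baumslag, Dyer and Miller
\cite{BDM}, who set out in 1983 to describe the homology of finitely
presented groups. They showed that the sequence $H_1(G),H_2(G),\dots$ is
uniformly recursively presented, with its first two terms finitely
generated. They proved the converse under the extra hypothesis that the
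presentations are {\em untangled}, which is a real restriction (see
\ref{untangled}). To our knowledge the full converse has remained open,
as has the corresponding problem for groups of type $\tF_\infty$.
\medskip

We solve both problems, at the level of homotopy types. The main result
is theorem \ref{main}: for $2\le n\le\infty$, {\em every connected
recursively enumerable complex which is homotopy equivalent to one with
finite $n$-skeleton receives an acyclic map from $BG$, for some group $G$
of type $\tF_n$}. Both hypotheses are necessary when the fundamental
group of the complex is finitely presented. The description of the
homology sequences is theorem \ref{homology}.
\medskip

The idea is as follows. We represent $X$ by a free simplicial group $F$,
multiply each $F_k$ by one large acyclic group $A$, and twist the face
maps in the direction of $A$. Any twisting gives a space with the right
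homology and the right finiteness properties. The difficulty is to make
it aspherical. If only finitely many levels are present, this can be done
by induction from the top level down. In general there is no top level.
We therefore specify the twisting by a program that knows its own index,
and that adds a new level only after it has contracted finitely many more
spheres. If the program waited forever, we would be in the finite case,
where all spheres can be contracted. So it never waits forever. Waiting
arguments of this kind are familiar in recursion theory, for instance
around the Rice--Shapiro theorem. The use of acyclic groups as building
blocks goes back to \cite{KT,BDH}.
\medskip

The paper is arranged as follows.
\medskip

Section 1 fixes the terminology and collects standard facts on recursive
presentations and on classifying spaces of categories.
\medskip

In section 2 we construct the group $A$ and the simplicial group $F$. The
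existence of $A$ is not claimed as new. An $\tF_\infty$ version of
Higman's embedding theorem has, as we recall, been announced in
\cite{OAI}, and the argument of section 2.1 follows our recollection of
that work, which we have not been able to consult. Embeddings into
acyclic groups preserving type $\tF_n$ are treated in \cite{PW}. We give
a full proof, which depends on neither reference.
\medskip

In section 3 we introduce twistings and prove the main theorem.
\medskip

Section 4 contains the applications to homology groups and Betti numbers,
and some examples.

\section{Preliminaries and notations}

\subsection{Finiteness conditions and acyclic maps}

\para All spaces have the homotopy type of CW complexes. For
$1\le n\le\infty$, a connected space is {\em of type $\tF_n$} if it is
homotopy equivalent to a CW complex with finitely many cells in each
dimension $\le n$. A group $G$ is of type $\tF_n$ if $BG$ is. Type
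$\tF_2$ means finitely presented, and a group of type $\tF_n$ for all
finite $n$ is of type $\tF_\infty$ (\cite{Geo}, 7.2).

A space is {\em recursive} if it is homotopy equivalent to a simplicial
complex with vertices in $\N$ whose set of simplices is recursively
enumerable (r.e.). We require no compatibility between this complex and
the one in the definition of type $\tF_n$.

\para\label{plus} A map $f:Y\to X$ of connected spaces is {\em acyclic}
if it induces isomorphisms in homology for every local coefficient system
on $X$. Then $\pi_1f$ is onto, its kernel $P$ is perfect, and $X$ is
homotopy equivalent to the plus construction of $Y$ with respect to $P$
\cite{HH}. If $P$ is the normal closure of $r$ elements, this is obtained
from $Y$ by attaching $r$ cells of dimension $2$ and $r$ cells of
dimension $3$.

\subsection{Recursive presentations}

\para\label{kleene} Let $W_0,W_1,\dots$ be a standard numbering of the
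r.e.\ sets of words in the letters $x_0^{\pm1},x_1^{\pm1},\dots$, and put
$$\Lambda_e=\langle x_0,x_1,\dots\mid W_e\rangle .$$
A sequence of groups is {\em uniformly recursively presented} if its
terms are isomorphic to the $\Lambda_{e(k)}$ for some computable function
$e$. Allowing r.e.\ sets of generators changes nothing: let $x_t$ stand
for the generator listed at time $t$, or for $1$ if there is none.

We use Kleene's recursion theorem (\cite{Rog}, chap.~11) in this form:
{\em if the sets of words $R(e)$ are r.e.\ uniformly in $e$, then
$W_e=R(e)$ for some $e$.}

\para\label{bdm} A finitely presented group is {\em universal} if it
contains a copy of every finitely presented group. By \cite{BDM}, {\em
there is an acyclic universal group}.

\begin{stat}{Lemma}\label{higman}
Let $U$ be universal. There is a total computable function $\omega(e,i)$,
whose values are words in the generators of $U$, such that for every $e$
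the assignment $x_i\mapsto\omega(e,i)$ defines an injective homomorphism
$\Lambda_e\to U$.
\end{stat}

\begin{pf}
The free product of all the $\Lambda_e$ is recursively presented. The
Higman--Neumann--Neumann construction embeds it, by explicit words, in a
recursively presented group on two generators (\cite{LS}, IV.3). By
Higman's theorem \cite{Hig} that group embeds in a finitely presented
group, hence in $U$. This last embedding is determined by two fixed
words.
\end{pf}

\subsection{Classifying spaces of categories}

We write $B\cD$ for the realization of the nerve of a small category
$\cD$. The following lemma is standard.

\begin{stat}{Lemma}\label{collage}
Suppose that the objects of $\cD$ are partitioned into those of two full
subcategories $\cD_+,\cD_-$, with no arrow from $\cD_-$ to $\cD_+$. Let
$\cM$ be the category whose objects are the arrows from $\cD_+$ to
$\cD_-$ and whose morphisms are commutative squares. Then the natural map
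from the double mapping cylinder of $B\cD_+\leftarrow B\cM\to B\cD_-$ to
$B\cD$ is a homotopy equivalence.
\end{stat}

\begin{pf}
For every functor $\mathcal E\to\cD$ we have
$\hocolim_{d\in\cD}B(\mathcal E\downarrow d)\simeq B\mathcal E$, and
homotopy colimits commute with double mapping cylinders. So we may
replace $\cD$ by $\cD\downarrow d$, that is, assume that $\cD$ has a
final object $d$. If $d\in\cD_+$, then $\cD_-$ and $\cM$ are empty. If
$d\in\cD_-$, then $B\cD_-$ is contractible and $\cM\to\cD_+$ has the
right adjoint $x\mapsto(x\to d)$. In both cases the cylinder is
contractible.
\end{pf}

\para\label{graph} Consider a connected graph of spaces whose vertex and
edge spaces are aspherical and whose attaching maps are
$\pi_1$-injective. Its universal cover is a tree of spaces, whose vertex
and edge spaces are universal covers of the given ones. In particular it
is contractible \cite{ScW}.

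\para\label{Pi} For a small category $\cL$, let $\Pi(\cL)$ be the group
with a generator $[u]$ for each arrow and the relations
$[u\circ v]=[u][v]$. It is the fundamental group of the space obtained
from $B\cL$ by identifying all vertices. Hence
$\pi_1(B\cL,x)\to\Pi(\cL)$ is the inclusion of a free factor, for every
object $x$.

\section{Construction of the groups $A$ and $F$}

\subsection{The group $A$}

The next lemma realizes in a group an array whose rows and columns all
have the same product. Such arrays were used by Greechie \cite{Gre} to
obtain orthomodular lattices without states.

\begin{stat}{Lemma}\label{array}
Let $U$ be finitely presented. There are a finitely presented group
$V(U)$, an injective homomorphism $\alpha:U\to V(U)$ and homomorphisms
$\gamma_{ij}:U\to V(U)$, for $1\le i\le4$ and $1\le j\le5$, with the
following properties. Two different $\gamma_{ij}$ in the same row or
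column have commuting images, and the product along each row and along
each column is $\alpha$. A finite presentation of $V(U)$, and the map
$\alpha$, can be computed from a finite presentation of $U$.
\end{stat}

\begin{pf}
Take the cone on the complete bipartite graph with four row vertices and
five column vertices. We define a simple complex of groups on it. Put
$U^5$ at the row vertices, $U^4$ at the column vertices, $U^2$ on the
edges of the graph, and $U$ on all other cells. Maps with source $U$ are
diagonal. On the edge $ij$, the element $(a,b)$ goes to the element of
$U^5$ with $a$ in place $j$ and $b$ elsewhere, and to the element of
$U^4$ with $a$ in place $i$ and $b$ elsewhere. Let $V(U)$ be the colimit,
$\alpha$ the map from the group of the apex, and $\gamma_{ij}(a)$ the
image of the element $(a,1)$ of the edge $ij$. Only the injectivity of
$\alpha$ needs proof.

Make the triangles Euclidean, with angle $\pi/2$ at the apex and $\pi/4$
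at the other corners. A simple complex of groups over a finite simply
connected Euclidean complex is strictly developable if its local
developments are nonpositively curved (\cite{BH}, II.12.28). In
particular its local groups then inject in the colimit. So it suffices to
check that circuits in the vertex links of the local developments have
length at least $2\pi$. At the apex the link is the bipartite graph, of
girth $4$.

At another vertex the group is $U^r$, with $r\ge4$. Let $D$ be the
diagonal, and $E_j$ the subgroup where all coordinates except possibly
the $j$-th agree. The link has an edge joining each coset $gD$ to each
$gE_j$. A circuit with $2p$ edges gives a relation $e_1\cdots e_p\in D$,
with $e_s\in E_{j_s}\setminus D$ and cyclically consecutive indices
distinct. If $p\le3$, the $j_s$ are pairwise distinct and there is a
further index $l$. The elements $e_2,\dots,e_p$ and the product have
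equal coordinates in places $j_1$ and $l$. Then so does $e_1$, which
forces $e_1\in D$. Hence the girth is at least $8$.
\end{pf}

For an injective endomorphism $\varphi$ of $U$, let $U*_\varphi$ be the
ascending HNN extension.

\begin{stat}{Lemma}\label{raise}
Let $U$ be of type $\tF_n$, $2\le n<\infty$, and let $\beta:V(U)\to U$ be
injective. Then $U*_{\beta\alpha}$ is of type $\tF_{n+1}$.
\end{stat}

\begin{pf}
Let $Y$ be a pointed $K(U,1)$ with finite $n$-skeleton $K$. Form the
wedge of copies $K_0$ and $K_{ij}$ of $K$, a copy of the product $K^5$
for each row, and a copy of $K^4$ for each column. Attach reduced
cylinders on $K$ so that $K_{ij}$ becomes homotopic to the $j$-th axis of
row $i$ and to the $i$-th axis of column $j$, and $K_0$ becomes homotopic
to each of the nine diagonals. We obtain a compact space $Q$.

Let $s\in\pi_nK$, with copies $s_0,s_{ij}\in\pi_nQ$. Since $\pi_n$
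preserves products, $s_0=\sum_js_{ij}$ for every $i$, and
$s_0=\sum_is_{ij}$ for every $j$. Thus $4s_0=5s_0$, and $s_0=0$.

As $Y$ is aspherical, the homomorphisms $\beta\gamma_{ij}$ are induced by
a map $Q\to Y$. We may take its restriction to $K_0$ to be a cellular map
$f:K\to K$ inducing $\beta\alpha$. The image of $Q$ is compact. So there
is a finite subcomplex $K'\supset K$ of $Y$, of dimension at most $n+1$,
in which $f_*(\pi_nK)$ vanishes.

The mapping torus $T$ of $f$ has fundamental group $U*_{\beta\alpha}$.
Its infinite cyclic cover is a mapping telescope of $f$. Hence
$\pi_iT=0$ for $2\le i<n$, and every map $S^n\to T$ is freely homotopic
to $f\circ s$ for some $s:S^n\to K$. Therefore the finite complex
$T\cup_KK'$ has the same fundamental group, and $\pi_i=0$ for
$2\le i\le n$. It can be made aspherical by adding cells of dimension
at least $n+2$.
\end{pf}

\begin{stat}{Proposition}\label{A}
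There is an acyclic universal group $A$ of type $\tF_\infty$.
\end{stat}

\begin{pf}
Let $U=P_2$ be acyclic and universal \ref{bdm}. Given a finite
presentation of a group $P_n\supset U$, lemma \ref{higman} computes an
embedding $\beta:V(P_n)\to U\subset P_n$. Put
$P_{n+1}=P_n*_{\beta\alpha}$. By lemma \ref{raise}, each $P_n$ is of type
$\tF_n$. The construction is effective, so the union of the $P_n$ is
recursively presented and has an embedding $\psi$ in $U$.

Since $\psi(P_n)\subset U\subset P_n$, the direct systems $(U,\psi)$ and
$(P_n,\psi)$ have the same limit. Hence $U*_\psi\cong P_n*_\psi$ for all
$n$, and $U*_\psi$ is of type $\tF_\infty$. Since $U$ is acyclic, the
stable letter $t$ gives a homology isomorphism $\Z\to U*_\psi$.

Higman's four-generator group $H$ is nontrivial and acyclic, and has a
finite classifying space \cite{DV}. Let $A$ be the amalgam of $U*_\psi$
and $H$ which identifies $t$ with a nontrivial element of $H$. It is
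universal and of type $\tF_\infty$, and it is acyclic by the
Mayer--Vietoris sequence.
\end{pf}

\subsection{The simplicial group $F$}

\para\label{kan} We recall some results of Kan \cite{Kan58,Kan59}. The
homotopy groups of a simplicial group $F$ are the homology groups of the
complex $N_kF=\bigcap_{i\ge1}\ker d_i$, with differential $d_0$. A {\em
CW basis} of $F$ is a set of elements of the groups $N_kF$ such that each
$F_k$ is freely generated by the basis elements of level $k$ and the
iterated degeneracies of those of lower level. The classifying space
$|\overline WF|$ is then homotopy equivalent to a CW complex with one
vertex and one $(k+1)$-cell for each basis element of level $k$. This is
compatible with passing to simplicial subgroups spanned by part of the
basis.

The loop group of a reduced simplicial set $Z$ has classifying space
equivalent to $|Z|$. It has a CW basis, computed from its nondegenerate
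generators by the substitutions $x\mapsto x\,(s_{i-1}d_ix)^{-1}$, for
$i=k,\dots,1$.
\medskip

In a recursive space of type $\tF_\infty$ we may be unable to compute how
many cells are needed in each dimension. We get around this by
discarding superfluous cells as they are discovered.

\begin{stat}{Proposition}\label{F}
Let $X$ be connected, recursive and of type $\tF_n$. There is a
simplicial group $F$ with $|\overline WF|\simeq X$ such that:
\begin{enumerate}
\item[(a)] the groups $F_k$ are uniformly recursively presented, and the
faces of the generators are given by computable words;
\item[(b)] $F_k$ is free of finite rank for every $k<n$.
\end{enumerate}
\end{stat}

\begin{pf}
Write $X$, up to homotopy, as a computable increasing union of finite
connected simplicial complexes, and collapse a compatible family of
maximal trees. The loop group $F^0$ of the result has a CW basis which
can be listed effectively, together with its faces, each element coming
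after those which occur in its faces.
\medskip

\noindent{\sc Trading a cell.} Let $E$ be a simplicial group with a
numbered CW basis. Call $(x,w,y)$ {\em admissible} if $x$ is a basis
element, of level $k$ say, and
$$w\in N_kE,\qquad y\in N_{k+1}E,\qquad d_0y=xw^{-1},$$
where all basis elements of level $k$ occurring in $w$ have smaller
number than $x$. Let $E'$ be obtained by imposing the relation $x=w$ and
its degeneracies, and then adjoining a basis element $z$ of level $k+2$
with $d_0z=y$. Its basis is that of $E$, with $x$ replaced by $z$.

The map $E\to E'$ is a weak equivalence; this is Whitehead's cell
trading. Indeed, let $E''$ be obtained from $E$ by adjoining basis
elements $y',z$ with $d_0y'=xw^{-1}$ and $d_0z=yy'^{-1}$. Replacing $y'$
by $yy'^{-1}$ in the basis shows that $E''$ is the free product of $E$
and a contractible free simplicial group. So $E\to E''$ is a weak
equivalence. Replacing instead $x$ by $xw^{-1}$ shows that $xw^{-1}$ and
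$y'$ are part of a basis and span a contractible subgroup. Collapsing
this subgroup is a weak equivalence $E''\to E'$.
\medskip

\noindent{\sc The construction.} We define weak equivalences
$F^0\to F^1\to\cdots$. Fix a computable list of formal triples $(x,w,y)$
in which each triple occurs infinitely often. At step $s$, carry out one
more step of the listing of the original basis, and examine the $s$-th
triple. If it is written in basis elements of $F^s$ already listed, and
is admissible in $F^s$, perform the trade and list the new element $z$.
Otherwise put $F^{s+1}=F^s$. The test is decidable, since the groups are
free. Basis elements are numbered in the order in which they are listed.

Let $F$ be the direct limit. It is weakly equivalent to $F^0$. The listed
elements, the relations $x=w$, and their degeneracies give presentations
as in (a). Call a listed element a {\em survivor} if it is never traded.
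By induction on the pair (level, number), the survivors and their
degeneracies generate $F$. A relation among them would hold in some
$F^s$, so the survivors form a CW basis. Let $C\simeq X$ be the
corresponding CW complex, with skeleta $C^{(i)}$.
\medskip

\noindent{\sc Finiteness.} Let $k<n$, and assume inductively that there
are finitely many survivors of level less than $k$, so that $C^{(k)}$ is
finite. Choose cellular maps $q:C\to P$ and $p:P\to C$, where $P$ has
finite $(k+1)$-skeleton, and a cellular homotopy $h$ from the identity to
$pq$. Let $C'$ be a finite subcomplex of $C^{(k+1)}$ containing
$C^{(k)}$, $p(P^{(k+1)})$ and $h(C^{(k)}\times[0,1])$. The homotopy $h$
compresses every cellular map $(D^i,S^{i-1})\to(C,C')$ with $i\le k+1$
into $C'$. So the pair $(C,C')$ is $(k+1)$-connected. For the
corresponding subgroup $F'\subset F$, the map $\pi_kF'\to\pi_kF$ is
therefore onto, and $\pi_{k-1}F'\to\pi_{k-1}F$ is injective if $k\ge1$.

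Let $x$ be a survivor of level $k$. By injectivity, $d_0x=d_0w_1$ for
some $w_1\in N_kF'$; if $k=0$, take $w_1=1$. By surjectivity,
$xw_1^{-1}=(d_0y)w_2$ with $w_2\in N_kF'$ and $y\in N_{k+1}F$. Suppose
that the number of $x$ exceeds those of all basis elements of $F'$. Then
the triple $(x,w_2w_1,y)$, written in survivors, is admissible in $F^s$
for all large $s$. So $x$ is traded, a contradiction. Hence there are
finitely many survivors of level $k$, which proves (b).
\end{pf}

\section{The realization theorem}

\subsection{Twisting data}

We fix $A$ as in proposition \ref{A}, and $X,n,F$ as in proposition
\ref{F}.

\para Let $\Inj(k,l)$ be the set of increasing injections $[k]\to[l]$,
where $[k]=\{0,\dots,k\}$. Each $\theta\in\Inj(k,l)$ gives a face map
$\theta^*:F_l\to F_k$. An {\em arrow} $l\to k$ is a triple
$$(\theta,f,a)\in\Inj(k,l)\times F_k\times A.$$

\begin{stat}{Definition}
Let $0\le m\le\infty$. A {\em twisting of height $m$} assigns an element
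$\lambda(\theta,v)\in A$ to each $\theta\in\Inj(k,l)$ and each arrow
$v=(\eta,g,b):p\to l$ with $p\le m$. We require that $\lambda(\id,v)=b$
and that, with the notation
\begin{equation}\label{comp}
(\theta,f,a)\circ v=\bigl(\eta\theta,\ f\cdot\theta^*g,\
a\cdot\lambda(\theta,v)\bigr),
\end{equation}
we have
\begin{equation}\label{cocycle}
\lambda(\theta,v\circ w)=\lambda(\theta,v)\,\lambda(\eta\theta,w)
\end{equation}
for every arrow $w:q\to p$ with $q\le m$.
\end{stat}

\para\label{cat} Relation (\ref{cocycle}) says that (\ref{comp}) is
associative. Taking $v=w=(\id,1,1)$ shows that the arrows $(\id,1,1)$ are
identities. So a twisting defines a category $\cG$, whose objects are the
integers $0\le k\le m$. The endomorphisms of $k$ form the group
$G_k=F_k\times A$. This group acts simply transitively, by composition,
on the arrows $l\to k$ with a given first component.

Forgetting the third component gives a functor $\cG\to\cC$, where $\cC$
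is the category defined in the same way with $A$ replaced by the trivial
group.

\begin{stat}{Proposition}\label{finite}
For any twisting of height $\infty$, the space $B\cG$ is of type $\tF_n$
and there is an acyclic map $B\cG\to X$.
\end{stat}

\begin{pf}
The category $\cC$ is the Grothendieck construction of the diagram of the
groups $F_k$ and their face maps. By \cite{Tho}, $B\cC$ is the homotopy
colimit of the $BF_k$. This is the fat realization of the simplicial
space $k\mapsto BF_k$. Hence $B\cC\simeq|\overline WF|\simeq X$.

Let $\cG_{\le k}$ be the full subcategory on the objects $0,\dots,k$. For
$k\ge1$, apply lemma \ref{collage} to it, with $\cD_+=G_k$ and
$\cD_-=\cG_{\le k-1}$. Let $\mathcal P$ be the poset of nonempty proper
subsets of $[k]$, ordered by reverse inclusion. Define a functor
$\cM\to G_k\times\mathcal P$ by recording the image of the first
component of an arrow, and the $G_k$-component of a square. It is
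surjective on objects, and fully faithful by the simple transitivity in
\ref{cat}. Since $B\mathcal P=S^{k-1}$, we get
$$B\cG_{\le k}\simeq B\cG_{\le k-1}\cup_{BG_k\times S^{k-1}}
\bigl(BG_k\times D^k\bigr).$$

The same holds for $\cC$, compatibly. Each map $BG_k\to BF_k$ is acyclic,
because $A$ is. By the Mayer--Vietoris sequence and passage to the limit,
$B\cG\to B\cC$ is acyclic.

Finally, the formula shows that $B\cG$ is equivalent to a CW complex with
one $(i+k)$-cell for each $i$-cell of a chosen $K(G_k,1)$. For $k<n$ the
group $G_k$ is of type $\tF_\infty$. For the other $k$ we choose a model
with a single vertex. This gives finitely many cells in each dimension
$\le n$.
\end{pf}

\para\label{links} Now let $m$ be finite. For $k\le m$, let $\cG^k$ be
the full subcategory of $\cG$ on the objects $k,\dots,m$. For $j<k$ we
define a category $\cL_j^k$ over $\cG^k$. Its objects over $l$ are the
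$\theta\in\Inj(j,l)$. For each such $\theta$ and each arrow
$v=(\eta,g,b):p\to l$, it has one morphism
$$(\theta,v):\eta\theta\longrightarrow\theta .$$
We call $\cL_j=\cL_j^{j+1}$ the {\em link} of $j$. By (\ref{cocycle}),
$\lambda$ defines a homomorphism $\Pi(\cL_j)\to A$. We say that the
twisting is {\em faithful} if this homomorphism is injective for every
$j<m$.

\begin{stat}{Proposition}\label{asph}
For a faithful twisting of finite height, $B\cG$ is aspherical.
\end{stat}

\begin{pf}
The spaces $B\cG^k$ are connected. Let $E^k$ be the universal cover of
$B\cG^k$, and $E_j^k\to E^k$ the pull-back of $B\cL_j^k\to B\cG^k$. We
prove the following by descending induction on $k$.
\begin{enumerate}
\item[(a$_k$)] $B\cG^k$ is aspherical.
\item[(b$_k$)] For $j<k$, the components of $E_j^k$ are contractible.
\item[(c$_k$)] For $j<k$, distinct vertices of $E_j^k$ over the same
vertex of $E^k$ lie in distinct components.
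\end{enumerate}
For $k=m$ these hold, because $B\cG^m=BG_m$ and
$E_j^m=\Inj(j,m)\times E^m$. Let $k<m$, and assume them for $k+1$.

Apply lemma \ref{collage} to $\cG^k$, with $\cD_+=\cG^{k+1}$ and
$\cD_-=G_k$. By \ref{cat}, $\theta\mapsto(\theta,1,1)$ defines an
equivalence $\cL_k\to\cM$. Its composite with $\cM\to G_k$ sends
$(\theta,v)$ to $(\theta^*g,\lambda(\theta,v))$. So $B\cG^k$ is
equivalent to the double mapping cylinder $Z$ of
\begin{equation}\label{cyl1}
B\cG^{k+1}\longleftarrow B\cL_k\longrightarrow BG_k .
\end{equation}
By (b$_{k+1}$) with $j=k$, each component of $B\cL_k$ is aspherical and
the left map is $\pi_1$-injective on it. The right map is
$\pi_1$-injective by faithfulness and \ref{Pi}. By \ref{graph}, the
universal cover $\widetilde Z$ is a tree of contractible spaces, over a
tree $T$. This proves (a$_k$).

Let $j<k$. The same argument identifies $B\cL_j^k$ with the double
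mapping cylinder of
\begin{equation}\label{cyl2}
B\cL_j^{k+1}\longleftarrow\Inj(j,k)\times B\cL_k\longrightarrow
\Inj(j,k)\times BG_k ,
\end{equation}
compatibly with the projection to (\ref{cyl1}). On objects the left map
is $(\sigma,\theta)\mapsto\theta\sigma$. Pull (\ref{cyl2}) back to
$\widetilde Z$. Over the vertices of $T$ of the left kind we find copies
of $E_j^{k+1}$. Over the edges, and over the vertices of the right kind,
we find products of $\Inj(j,k)$ with contractible spaces. All components
of these pieces are contractible. So $E_j^k$ is homotopy equivalent to
the graph $T'$ which has these components as vertices and edges.

We claim that the map of graphs $T'\to T$ is locally injective. This is
clear at vertices of the right kind. Two edges of $T'$ over the same edge
of $T$ are indexed by elements $\sigma\ne\sigma'$ of $\Inj(j,k)$. Choose
a vertex in the corresponding edge space of $\widetilde Z$, lying over an
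object $\theta$ of $\cL_k$. Its two lifts are sent to vertices of
$E_j^{k+1}$ which lie over one vertex of $E^{k+1}$ and are indexed by
$\theta\sigma$ and $\theta\sigma'$. These differ, since $\theta$ is
injective. By (c$_{k+1}$) the two edges have different left ends, which
proves the claim.

A locally injective map from a connected graph to a tree is injective.
So each component of $T'$ is a tree, which gives (b$_k$). Moreover,
distinct vertices of $T'$ over one vertex of $T$ lie in distinct
components of $T'$. Together with (c$_{k+1}$), this gives (c$_k$).
\end{pf}

\subsection{The theorem}

\begin{stat}{Theorem}\label{main}
Let $2\le n\le\infty$, and let $X$ be a connected CW complex with
finitely presented fundamental group. The following are equivalent:
\begin{enumerate}
\item[(a)] there are a group $G$ of type $\tF_n$ and an acyclic map
$BG\to X$;
\item[(b)] $X$ is recursive and of type $\tF_n$.
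\end{enumerate}
\end{stat}

\begin{note}{Remark}
One cannot simply pass to the limit in proposition \ref{asph}. A new
level adds relations to the groups $\Pi(\cL_j)$, so the restriction of a
faithful twisting to a smaller height need not be faithful. We will not
show that the truncations of our infinite twisting are aspherical, only
that their union is.
\end{note}

\subsection{The proof}

\noindent{\bf First part: (a) implies (b).}

\para\label{BG} If $G$ is finitely presented, $BG$ is recursive. Indeed,
start with a finite connected simplicial complex with fundamental group
$G$. For every $i\ge2$ and every simplicial map from an iterated
barycentric subdivision of $\partial\Delta^{i+1}$ to the part already
constructed, attach at some later step a simplicial mapping cone. This
enumerates a $K(G,1)$.

Under (a), the kernel of $G\to\pi_1X$ is the normal closure of finitely
many elements, since $\pi_1X$ is finitely presented. By \ref{plus}, $X$
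is obtained up to homotopy by attaching finitely many cells to $BG$. So
it is recursive and of type $\tF_n$.
\bigskip

\noindent{\bf Second part: (b) implies (a).}
\medskip

We keep the notations of section 3.1. By proposition \ref{finite}, it
suffices to find a twisting of height $\infty$ for which $B\cG$ is
aspherical.

\para\label{codes} {\sc Codes.} A {\em code} is a triple $(\theta,f,a)$,
where $\theta\in\Inj(k,l)$ and $f,a$ are words in the generators of $F_k$
and of $A$. It represents an arrow $l\to k$. We write $v\equiv v'$ if two
codes represent the same arrow. By proposition \ref{F}, (a), this
relation is r.e.

Introduce a symbol $[\theta,v]$ for each $\theta\in\Inj(k,l)$ with $k<l$
and each code $v$ of an arrow with target $l$. Identify these symbols
computably with the letters $x_0,x_1,\dots$ Apply lemma \ref{higman} to
$A$. For {\em every} $e\in\N$ we obtain words
$$\lambda_e(\theta,v)=\omega(e,[\theta,v])$$
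in the generators of $A$. Let $\lambda_e(\id,v)$ be the third component
of $v$. Formula (\ref{comp}), read with $\lambda_e$ and with fixed
computable lifts of the maps $\theta^*$ to words, defines an operation
$\circ_e$ on composable codes. It is total and computable, uniformly in
$e$. At this point it need not be associative or compatible with
$\equiv$.

\para {\sc Relations.} For $m\in\N$, let $R_m(e)$ be the set of relators
expressing
\begin{align*}
[\theta,v]&=[\theta,v'] &&\text{if } v\equiv v',\\
[\theta,v\circ_ew]&=[\theta,v]\,[\eta\theta,w]
&&\text{if $\eta$ is the first component of $v$,}
\end{align*}
for all codes whose sources are at most $m$. These sets increase with $m$
and are r.e.\ uniformly in $(e,m)$. Let $R_\infty(e)$ be their union.

\begin{stat}{Lemma}\label{self}
Let $m\le\infty$, and suppose that $W_e=R_m(e)$. Then $\lambda_e$ induces
a twisting of height $m$. If $m$ is finite, this twisting is faithful.
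\end{stat}

\begin{pf}
The words $\lambda_e(\theta,v)$ define an injective homomorphism
$\Lambda_e\to A$. By the relations of the first kind, the element of $A$
represented by $\lambda_e(\theta,v)$ depends only on $\theta$ and the
arrow represented by $v$, if its source is at most $m$. Those of the
second kind give (\ref{cocycle}) for $\theta\ne\id$. For $\theta=\id$,
(\ref{cocycle}) follows from (\ref{comp}). So we have a twisting, and
$\circ_e$ represents the composition of $\cG$.

Suppose $m$ is finite. Fix $k<m$, and consider the symbols $[\theta,v]$
such that $\theta$ has domain $[k]$ and $v$ has source at most $m$. With
the relations among them, they form a presentation of $\Pi(\cL_k)$. No
relation mixes different values of $k$, and the remaining symbols occur
in no relation. Hence $\Lambda_e$ is the free product of the
$\Pi(\cL_k)$ and a free group. So each $\Pi(\cL_k)$ injects in $A$.
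\end{pf}

\para\label{spheres} {\sc Spheres.} Let $K$ be a finite ordered
simplicial complex. An {\em $e$-labelling} of $K$ assigns an integer
$c(x)\ge0$ to each vertex, and a code $c(x,y)$ of an arrow $c(x)\to c(y)$
to each edge $x<y$, so that
$$c(y,z)\circ_ec(x,y)\equiv c(x,z)$$
for each triangle $x<y<z$. Its {\em height} is the largest $c(x)$.

An {\em $e$-sphere} is an $e$-labelling of a barycentric subdivision
$\sd^r\partial\Delta^{i+1}$, with $i\ge2$. A {\em filling} of it is an
$e$-labelling of some $\sd^{r'}\Delta^{i+1}$, $r'\ge r$, whose
restriction to the boundary is the pull-back of the sphere by the
iterated last vertex map. Collapsed edges receive the code $(\id,1,1)$.
These notions make sense for every $e$. Being an $e$-sphere, and being a
filling of a given $e$-sphere, are r.e.\ conditions uniformly in $e$.

Suppose that $\lambda_e$ induces a twisting of height $m\le\infty$. Then
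the $e$-labellings of $K$ of height at most $m$ represent exactly the
simplicial maps from $K$ to the nerve $N\cG$. Kan's map
$N\cG\to\mathrm{Ex}^\infty N\cG$ is a weak equivalence to a Kan complex
\cite{Kan57}. It follows that {\em $B\cG$ is aspherical if and only if
every $e$-sphere of height at most $m$ has a filling of height at most
$m$.}

\para {\sc The fixed point.} Enumerate the $e$-spheres, uniformly in $e$.
Let $\Sigma_m(e)$ be the finite set of those of height at most $m$ which
appear in the first $m$ steps. Say that {\em $e$ passes test $m$} if
every member of $\Sigma_m(e)$ has a filling of height at most $m$. This
is an r.e.\ condition on $(e,m)$. Put
$$R(e)=\bigcup\bigl\{R_m(e)\ :\ e\text{ passes all tests }m'<m\bigr\}.$$
These sets are r.e.\ uniformly in $e$. By \ref{kleene}, we can fix $e$
with $W_e=R(e)$.

Suppose that $e$ fails some test, and let $m$ be the first one. Then
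$W_e=R_m(e)$. By lemma \ref{self}, $\lambda_e$ induces a faithful
twisting of height $m$. By proposition \ref{asph} and \ref{spheres},
every $e$-sphere of height at most $m$ has a filling of height at most
$m$. So $e$ passes test $m$, a contradiction.

Thus $e$ passes all tests, and $W_e=R_\infty(e)$. By lemma \ref{self},
$\lambda_e$ induces a twisting of height $\infty$. Every $e$-sphere lies
in some $\Sigma_m(e)$, and therefore has a filling. By \ref{spheres},
$B\cG$ is aspherical. By proposition \ref{finite}, the group
$G=\pi_1B\cG$ satisfies (a). This proves theorem \ref{main}.
\hfill Q.E.D.

\section{Applications}

\subsection{The homology of groups of type $\tF_n$}

\begin{stat}{Theorem}\label{homology}
Let $2\le n\le\infty$, and let $H_1,H_2,\dots$ be abelian groups. There
is a group $G$ of type $\tF_n$ with $H_i(G;\Z)\cong H_i$ for all $i\ge1$
if and only if the sequence is uniformly recursively presented and $H_i$
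is finitely generated for all $i\le n$.
\end{stat}

\begin{pf}
The conditions are necessary. Finite generation is clear, and the cycles
and boundaries of the complex in \ref{BG} can be enumerated.

Conversely, let $M_1$ be a finite connected complex whose only reduced
homology is $H_1$, in degree $1$. For $i\ge2$, let $H_{i,s}$ be the
abelian group presented by the first $s$ generators of $H_i$ and the
relations among them listed by time $s$. Then
$H_i=\varinjlim_sH_{i,s}$. Using the Smith normal form, compute a finite
simply connected Moore complex $M_{i,s}$, with an identification of its
homology in degree $i$ with $H_{i,s}$. The homomorphism
$H_{i,s}\to H_{i,s+1}$ is induced by a simplicial map from an iterated
barycentric subdivision of $M_{i,s}$ to $M_{i,s+1}$, and one can be found
by search. The mapping telescope $M_i$ is a simply connected Moore space
for $H_i$ in degree $i$. It has a triangulation which is r.e.\ uniformly
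in $i$.

So $X=\bigvee_{i\ge1}M_i$ is recursive. For $i\ge2$, the space $M_i$ is
equivalent to a complex with one vertex and other cells only in
dimensions $i$ and $i+1$, finite in number if $H_i$ is finitely
generated. Hence $X$ is of type $\tF_n$, and theorem \ref{main} applies.
\end{pf}

\begin{note}{Remark}\label{untangled}
A presentation of an abelian group is untangled if its relators form a
basis of the subgroup they generate. For a uniform sequence of such
presentations, the set of $i$ for which $H_i$ has an element of order $2$
is r.e., because this happens exactly when the relators are linearly
dependent modulo $2$. Now put $H_i=0$ if the $i$-th Turing machine halts,
and $H_i=\Z/2$ otherwise. This sequence has no uniform untangled
presentation, so it is not covered by the realization theorem of
\cite{BDM}. By theorem \ref{homology}, it is the homology of a group of
type $\tF_\infty$.
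\end{note}

\subsection{Betti numbers}

\begin{stat}{Corollary}
A sequence $(b_i)_{i\ge1}$ of natural numbers is the sequence of rational
Betti numbers of a group of type $\tF_\infty$ if and only if the set
$\{(i,r):1\le r\le b_i\}$ belongs to the class $\Sigma^0_2$ of the
arithmetical hierarchy.
\end{stat}

\begin{pf}
The rank of $H_i$ is at least $r$ if and only if there are $r$ words no
nontrivial integral combination of which follows from the relations. For
a uniformly recursively presented sequence this is a $\Sigma^0_2$
condition.

Conversely, suppose that $1\le r\le b_i$ is equivalent to
$\exists x\,\forall y\ P(i,r,x,y)$, with $P$ decidable. We enumerate a
presentation of an abelian group $H_i$. For each $r\ge1$, list a
generator $g_{r,0}$. After listing $g_{r,x}$, search for a $y$ for which
$P(i,r,x,y)$ fails. If one is found, impose $g_{r,x}=0$ and list
$g_{r,x+1}$. For each $r$, exactly one generator survives if $r\le b_i$,
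and none otherwise. So $H_i\cong\Z^{b_i}$, and theorem \ref{homology}
applies.
\end{pf}

In particular every computable sequence occurs. So does the busy beaver
function, which eventually exceeds every computable function. For
finitely presented groups, very rapid growth of Betti numbers was
obtained in \cite{NW}.

\subsection{Examples}

\para The standard simplicial models of the spaces $K(\pi,k)$, with $\pi$
finitely generated abelian, and the James models of the spaces
$\Omega S^{k+1}$, are computable for $k\ge1$. These spaces are of type
$\tF_\infty$. Each of them therefore receives an acyclic map from the
classifying space of a group of type $\tF_\infty$. Such a map preserves
cup products and cohomology operations. For instance, there is a group of
type $\tF_\infty$ whose integral cohomology ring is $\Z[x]$, with $x$ of
degree $2$.

\para The space $BGL(\Z)^+$ is recursive, since it is obtained from the
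nerve of $GL(\Z)$ by attaching two cells. Its fundamental group is finite
and its homotopy groups are finitely generated \cite{Qui}, so it is of
type $\tF_\infty$. Hence the groups $K_i(\Z)$, $i\ge1$, are the homotopy
groups of a plus construction of a single group of type $\tF_\infty$.

\subsection{Further questions}

The construction uses a universal group and gives no control of the word
problem. We do not know which spaces arise in theorem \ref{main} if $G$
is required to have solvable word problem, or to be residually finite.

\begin{thebibliography}{99}

\bibitem{BDH} G.~Baumslag, E.~Dyer and A.~Heller.
The topology of discrete groups.
{\em J. Pure Appl. Algebra} 16 (1980), 1--47.

\bibitem{BDM} G.~Baumslag, E.~Dyer and C.~F.~Miller III.
On the integral homology of finitely presented groups.
{\em Topology} 22 (1983), 27--46.

\bibitem{BH} M.~R.~Bridson and A.~Haefliger.
{\em Metric spaces of non-positive curvature}. Springer, 1999.

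\bibitem{DV} E.~Dyer and A.~T.~Vasquez.
Some small aspherical spaces.
{\em J. Austral. Math. Soc.} 16 (1973), 332--352.

\bibitem{Geo} R.~Geoghegan.
{\em Topological methods in group theory}. Springer, 2008.

\bibitem{GS} \'E.~Ghys and V.~Sergiescu.
Sur un groupe remarquable de diff\'eomorphismes du cercle.
{\em Comment. Math. Helv.} 62 (1987), 185--239.

\bibitem{Gre} R.~J.~Greechie.
Orthomodular lattices admitting no states.
{\em J. Combin. Theory Ser. A} 10 (1971), 119--132.

\bibitem{HH} J.-C.~Hausmann and D.~Husemoller.
Acyclic maps. {\em Enseign. Math.} 25 (1979), 53--75.

\bibitem{Hig} G.~Higman.
Subgroups of finitely presented groups.
{\em Proc. Roy. Soc. London Ser. A} 262 (1961), 455--475.

\bibitem{Kan57} D.~M.~Kan.
On c.s.s.\ complexes. {\em Amer. J. Math.} 79 (1957), 449--476.

\bibitem{Kan58} D.~M.~Kan.
A combinatorial definition of homotopy groups.
{\em Ann. of Math.} 67 (1958), 282--312.

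\bibitem{Kan59} D.~M.~Kan.
A relation between CW-complexes and free c.s.s.\ groups.
{\em Amer. J. Math.} 81 (1959), 512--528.

\bibitem{KT} D.~M.~Kan and W.~P.~Thurston.
Every connected space has the homology of a $K(\pi,1)$.
{\em Topology} 15 (1976), 253--258.

\bibitem{Lea} I.~J.~Leary.
A metric Kan--Thurston theorem. {\em J. Topol.} 6 (2013), 251--284.

\bibitem{LS} R.~C.~Lyndon and P.~E.~Schupp.
{\em Combinatorial group theory}. Springer, 1977.

\bibitem{Mau} C.~R.~F.~Maunder.
A short proof of a theorem of Kan and Thurston.
{\em Bull. London Math. Soc.} 13 (1981), 325--327.

\bibitem{NW} A.~Nabutovsky and S.~Weinberger.
Betti numbers of finitely presented groups and very rapidly growing
functions. {\em Topology} 46 (2007), 211--223.

\bibitem{OAI} OpenAI.
Preprint on a universal group of type $\tF_\infty$, 2026
(cited from memory).

\bibitem{PW} M.~Palmer and X.~Wu.
Preprint on embeddings into acyclic groups by means of labelled Thompson
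groups, 2025 (cited from memory).

\bibitem{Qui} D.~Quillen.
Finite generation of the groups $K_i$ of rings of algebraic integers.
In {\em Algebraic $K$-theory I}, Lecture Notes in Math. 341, 179--198.
Springer, 1973.

\bibitem{Rog} H.~Rogers.
{\em Theory of recursive functions and effective computability}.
McGraw-Hill, 1967.

\bibitem{ScW} P.~Scott and C.~T.~C.~Wall.
Topological methods in group theory.
In {\em Homological group theory}, London Math. Soc. Lecture Note Ser.
36, 137--203. Cambridge Univ. Press, 1979.

\bibitem{SW} M.~Szymik and N.~Wahl.
The homology of the Higman--Thompson groups.
{\em Invent. Math.} 216 (2019), 445--518.

\bibitem{Tho} R.~W.~Thomason.
Homotopy colimits in the category of small categories.
{\em Math. Proc. Cambridge Philos. Soc.} 85 (1979), 91--109.

\end{thebibliography}
\end{document}
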